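\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{mainagain}{Theorem \ref{main}}

\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bc}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\p}{\mathfrak p}
\newcommand{\AF}{\mathbf{AF}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title[Abelian schemes over totally real Galois fields]{Abelian varieties with everywhere good reduction over totally real Galois fields}
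\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a nonzero abelian variety with everywhere good reduction over every totally real Galois number field outside an explicit list of fourteen cyclic fields of degree at most five. In particular, the analogue of the theorem of Abrashkin and Fontaine fails over every non-abelian Galois field which is totally real or CM.
\end{abstract}
\maketitle

\section{Introduction}

Answering a question of Shafarevich, Abrashkin \cite{Ab} and Fontaine \cite{Fo} showed that there is no nonzero abelian scheme over $\bz$. For an arbitrary number field $K$ one can consider the statement
\[\AF(K):\quad\text{every abelian variety over $K$ with everywhere good reduction is zero}\]
and ask for which $K$ it holds. Schoof has answered this question for real quadratic fields \cite{Sch25} and, up to two cases depending on the generalized Riemann hypothesis (GRH), for cyclotomic fields \cite{Sch03}. In this article we treat all totally real Galois fields, with no restriction on the Galois group. We prove that only finitely many of them satisfy $\AF(K)$, and that none of degree $\geq 6$ does, see Thm.~\ref{main} below.

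Our results are existence results and do not depend on any conjecture. They leave fourteen fields. For nine of these $\AF(K)$ is known, and for two more it is known under GRH. We are not able to decide the remaining three.

\subsection{Earlier work on $\AF(K)$}\label{earlier}
By \cite{Sch25}[Thm.~1.1] a real quadratic field satisfies $\AF(K)$ if and only if its discriminant is at most $21$. By \cite{Sch03} the statement $\AF(\bq(\zeta_f))$ holds for $f=1,3,4,5,7,8,9,12$, holds under GRH for $f=11,15$, and fails for all other conductors $f$. We refer to \cite{BMP} for the role of $\AF(K)$ in the classification of smooth projective curves and surfaces over $\co_K$.

Three sources of abelian varieties with everywhere good reduction are classical, and we use all of them. The first consists of newforms whose level is the conductor of their character. It goes back to Shimura and Casselman \cite{Cas}, and the examples in \cite{Sch03} are likewise factors of $J_1(f)$. The second consists of unramified Hecke characters, which were used for elliptic curves by Rohrlich \cite{Ro}. The third consists of Shimura curves of level one over totally real fields of odd degree. Shimura curves of small genus were bounded by Long, Maclachlan and Reid \cite{LMR} and by Voight \cite{Vo}, following Zograf \cite{Zo}.

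None of these constructions applies directly to a general totally real field of even degree. Over such a field there is no quaternion algebra which is split at all finite places and at exactly one infinite place. If $K$ is Galois we can instead apply the third construction to the fixed field of a Sylow $2$-subgroup. This shows that $\AF(K)$ forces $\Gal(K/\bq)$ to be solvable. In the solvable case the ramification of $K$ then produces either a classical newform or a Hecke character of the required kind.

\subsection{Statement of the main result}

\begin{defn}\label{list}
Let $\E$ be the set of the fourteen real cyclic fields with the following degrees and conductors.
\[\begin{array}{c|c|c|c|c|c}
\text{\rm degree}&1&2&3&4&5\\ \hline
\text{\rm conductor}&1&5,\,8,\,12,\,13,\,17,\,21&7,\,9,\,13,\,19&15,\,17&11
\end{array}\]
\end{defn}

\begin{thm}\label{main}
Let $K$ be a totally real number field, Galois over $\bq$. If $K\notin\E$ then there exists a nonzero abelian variety over $K$ with everywhere good reduction.
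\end{thm}

The statement $\AF(K)$ passes to subfields. By the results recalled in subsection \ref{earlier} it therefore holds for $\bq$, for the six quadratic fields in $\E$ and for the cubic fields of conductor $7$ and $9$. Under GRH it holds for the fields of conductor $11$ and $15$, so that the bound five on the degree is then sharp. The undecided fields are the cubic fields of conductor $13$ and $19$ and the quartic field of conductor $17$.

For CM fields we obtain

\begin{cor}\label{cmcor}
Let $K$ be a CM field, Galois over $\bq$, which satisfies $\AF(K)$. Then $K$ is abelian of degree at most $10$, and at most two primes ramify in $K$.
\end{cor}

\subsection{Outline of this article}
In section \ref{cm} we recall how $\AF(K)$ behaves in unramified extensions and construct abelian schemes with complex multiplication. In section \ref{modular} we construct newforms of weight two with prescribed ramification. Prop.~\ref{abelian} is the abelian case of Thm.~\ref{main}, and Prop.~\ref{supercuspidal} deals with dihedral decomposition groups. In section \ref{shimura} we bound the degree and the discriminant of a totally real field of odd degree satisfying $\AF(K)$. These results are combined in section \ref{sec:main}.

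\section{Unramified extensions and complex multiplication}\label{cm}

We call an extension of number fields \emph{unramified} if it is unramified at all finite places, and we denote by $K^{ur}$ the maximal unramified extension of $K$ in $\overline{\bq}$. We write $\bq_p^{nr}$ for the maximal unramified extension of $\bq_p$.

\subsection{Unramified extensions}

\begin{lem}\label{ur}
If $\AF(K)$ holds then $\AF(M)$ holds for every number field $M\subset K^{ur}$.
\end{lem}

\begin{proof}
An abelian scheme over $\co_M$ pulls back to $\co_{KM}$. Its Weil restriction along the finite \'etale map $\co_K\to\co_{KM}$ is an abelian scheme over $\co_K$.
\end{proof}

\begin{lem}\label{genus}
Let $K/\bq$ be Galois and let $I\subseteq D$ be an inertia and a decomposition group at a prime $p$.

a) If $p$ is odd and $|I|$ is even then $\sqrt{p^*}\in K^{ur}$, where $p^*=(-1)^{(p-1)/2}p$.

b) If $D$ is abelian and the prime $\ell$ divides $|I|$ then $K^{ur}$ contains a cyclic extension of $\bq$ of degree $\ell$.
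\end{lem}

\begin{proof}
For a number field $M\subset\bq(\mu_{p^\infty})$ the extension $KM/K$ is unramified if $M\subset K_\p\bq_p^{nr}$, where $\p$ is a prime above $p$. In case a) the tame quotient of $I$ has even order. Hence $K_\p\bq_p^{nr}$ contains the unique quadratic extension of $\bq_p^{nr}$. In case b) the local Kronecker--Weber theorem gives $K_\p\bq_p^{nr}=M\bq_p^{nr}$ for some $M\subset\bq(\mu_{p^\infty})$ of degree $|I|$.
\end{proof}

\begin{lem}\label{classnumber}
Let $L\in\E$. Every unramified abelian extension of $L$ is abelian over $\bq$. If the conductor of $L$ is a prime power then $L$ has narrow class number one.
\end{lem}

\begin{proof}
For all conductors $f$ in Definition \ref{list} the field $\bq(\zeta_f)$ has class number one \cite{MM}, hence it contains the narrow Hilbert class field of $L$. If $f$ is a power of $p$ then $\bq(\zeta_f)/L$ is totally ramified above $p$.
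\end{proof}

\subsection{Hecke characters of conductor one}
In this subsection $E$ is a CM field, Galois over $\bq$, with maximal real subfield $K$. We assume that $E/K$ is unramified. Let $w_E$ be the number of roots of unity in $E$. The map $u\mapsto u/\bar u$ embeds $\co_E^\times/\co_K^\times$ into the group of roots of unity of $E$, and we choose a unit $u_0$ generating this cyclic quotient. For a CM type $\Phi\subset\Gal(E/\bq)$ we set
\[N_\Phi(a):=\prod_{\sigma\in\Phi}\sigma(a).\]

\begin{prop}\label{cmprop}
a) If $N_\Phi(u_0)=1$ for some CM type $\Phi$ then $\AF(K)$ fails.

b) Such a CM type exists if $[K:\bq]\geq w_E-1$.
\end{prop}

\begin{proof}
A unit $u\in\co_K^\times$ is a local norm from $E$ at all finite places. By the product formula it is negative at an even number of real places. So for every $\Phi$ we have
\begin{equation}\label{normone}
N_\Phi(u)=N_{K/\bq}(u)=1\qquad(u\in\co_K^\times).
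\end{equation}

In the situation of a) the map $N_\Phi$ is therefore trivial on $\co_E^\times$. Hence $(a)\mapsto N_\Phi(a)$ is well defined on principal fractional ideals. It extends to a homomorphism $\psi$ from the group of all fractional ideals of $E$ to $\overline{\bq}^\times$, which is an algebraic Hecke character of conductor one. We have $|\psi(\mathfrak a)|^2=N\mathfrak a$ in every complex embedding, so the values of $\psi$ lie in a CM field $T\supseteq E$, which we may take to be Galois over $\bq$. The CM type
\[\Psi:=\{\tau\in\Gal(T/\bq):\ \tau^{-1}|_E\in\Phi\}\]
has reflex field contained in $E$, and the associated reflex norm $E^\times\to T^\times$ is $N_\Phi$.

By a theorem of Casselman \cite{CCO}[Thm.~2.5.2], a $T$-valued algebraic Hecke character whose algebraic part is this reflex norm is the Hecke character of an abelian variety over $E$ of CM type $(T,\Psi)$. That abelian variety has good reduction wherever the character is unramified \cite{ST}[\S 7]. Hence $\AF(E)$ fails, and so does $\AF(K)$ by Lemma \ref{ur}.

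To prove b) let $m\leq w_E$ be the order of $\xi=u_0/\bar u_0$ and start with any CM type $\Phi$. Since $u_0^m\in\co_K^\times$ we have $N_\Phi(u_0)\in\mu_m$ by (\ref{normone}). Replacing one element $\sigma\in\Phi$ by its complex conjugate multiplies $N_\Phi(u_0)$ by $\sigma(\xi)^{-1}$, a generator of $\mu_m$. A nonempty proper subset of $\mu_m$ is not stable under multiplication by a generator. By induction on $k$, the subproducts of a sequence of $k$ generators therefore take at least $\min(k+1,m)$ values. For $k=[K:\bq]$ they exhaust $\mu_m$.
\end{proof}

\section{Modular forms with prescribed ramification}\label{modular}

Let $g$ be a newform of weight two with automorphic representation $\pi=\otimes\pi_p$. We denote by $r_p(g)$ the Weil--Deligne representation attached to $\pi_p$ by the local Langlands correspondence.

\begin{lem}\label{goodred}
Let $K/\bq$ be Galois. Assume that for every prime $p$ the representation $r_p(g)$ has zero monodromy operator and is trivial on the inertia group of $\overline{\bq}_p/K_\p$, where $\p\mid p$. Then $\AF(K)$ fails.
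\end{lem}

\begin{proof}
Let $A_g$ be the abelian variety over $\bq$ attached to $g$. For $\ell\neq p$ the Weil--Deligne representation of its $\ell$-adic Tate module at $p$ is a sum of conjugates of $r_p(g)$, up to Frobenius semisimplification, duality and unramified twist \cite{Car2}. So $A_g$ has everywhere good reduction over $K$ by the criterion of N\'eron--Ogg--Shafarevich \cite{ST}[Thm.~1].
\end{proof}

We also recall the following standard fact.
\begin{itemize}
\item[$(*)$] If the conductor of $\pi_p$ equals that of its central character $\chi_p$ then $r_p(g)$ has zero monodromy operator and restricts to $1\oplus\chi_p$ on inertia.
\end{itemize}
Indeed, the conductor of a special or supercuspidal representation is strictly larger than that of its central character. The same holds for a principal series induced from two ramified characters.

\subsection{Real abelian fields}

\begin{prop}\label{abelian}
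A real abelian field $K$ satisfying $\AF(K)$ belongs to $\E$.
\end{prop}

\begin{proof}
Let $\chi\neq1$ be a character of $\Gal(K/\bq)$, viewed as an even primitive Dirichlet character of conductor $f$. The space $S_2(f,\chi)$ is spanned by newforms, so it vanishes by $(*)$ and Lemma \ref{goodred}. Let $\omega(f)$ be the number of prime divisors of $f$ and set
\begin{equation}\label{ab}
\iota(f):=f\prod_{p\mid f}\Bigl(1+\frac1p\Bigr),\qquad
a(\chi):=\sum_{x^2+1=0}\chi(x),\qquad b(\chi):=\sum_{x^2+x+1=0}\chi(x)
\end{equation}
where $x$ runs through $\bz/f\bz$. The formula of Cohen and Oesterl\'e \cite{CO} reads
\[\dim S_2(f,\chi)=\frac{\iota(f)}{12}-2^{\omega(f)-1}-\frac{a(\chi)}4-\frac{b(\chi)}3 .\]
Both sums in (\ref{ab}) have at most $2^{\omega(f)}$ terms, hence $\iota(f)\leq 13\cdot2^{\omega(f)}$. Since $f\not\equiv2\bmod 4$ and $f\neq3,4$, this leaves eighteen values of $f$. For twelve of them both sums are empty and we find
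\[\begin{array}{c|cccccccccccc}
f&8&9&11&12&15&16&20&23&24&28&33&35\\ \hline
\dim S_2(f,\chi)&0&0&0&0&0&1&1&1&2&2&2&2
\end{array}\]
The even primitive characters of conductor $8,9,11,12,15$ have order $2,3,5,2,4$, respectively. For the other six values we find
\[\begin{array}{c|c|c|ccc|ccc|cc|cc}
f&5&7&13&13&13&17&17&17&19&19&21&21\\ \hline
\text{order of }\chi&2&3&2&3&6&2&4&8&3&9&2&6\\
a(\chi)&-2&0&-2&2&-2&2&2&-2&0&0&0&0\\
b(\chi)&0&-1&2&-1&-1&0&0&0&2&-1&2&-1\\ \hline
\dim S_2(f,\chi)&0&0&0&0&1&0&0&1&0&1&0&1
\end{array}\]
So every character of $\Gal(K/\bq)$ cuts out a field in $\E$, and it remains to show that the character group is cyclic. It has no element of order $6$, $10$ or $15$, hence it has prime power order. The product of two distinct quadratic characters in our list has conductor at least $24$. The product of two cubic characters in our list with distinct conductors has conductor at least $63$. There is only one quintic field in $\E$. Hence the character group has at most one subgroup of prime order, and is cyclic.
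\end{proof}

\subsection{Supercuspidal types}
Newforms with prescribed inertial types were counted by Weinstein \cite{We}. We need the following case, for which we give a direct argument that also covers wildly ramified types.

\begin{prop}\label{supercuspidal}
Let $\eta$ be the even quadratic character of conductor $\Delta\in\{5,8,12,13,17,21\}$ and let $p\nmid\Delta$ be a prime with $(p,\Delta)\neq(2,5),(2,13)$. Let $\tau$ be an irreducible two-dimensional complex representation of $\Gal(\overline{\bq}_p/\bq_p)$ with finite image and unramified determinant. Then there is a newform $g$ of weight two such that all $r_q(g)$ have zero monodromy operator, and $r_q(g)$ agrees on inertia with $\tau$ for $q=p$ and with $1\oplus\eta$ for $q\neq p$.
\end{prop}

\begin{proof}
Let $\pi(\tau)$ be the supercuspidal representation of $\GL_2(\bq_p)$ attached to $\tau$. There is a smooth irreducible representation $\sigma_p$ of $\GL_2(\bz_p)$ such that the irreducible smooth representations of $\GL_2(\bq_p)$ containing $\sigma_p$ are exactly the unramified twists of $\pi(\tau)$ \cite{He}. The centre acts trivially on $\sigma_p$ since $\det\tau$ is unramified. Let $\sigma_\Delta$ be the representation of $\GL_2(\bz/\Delta\bz)$ induced from the character of the upper triangular subgroup given by $\eta$ on the lower right entry. Then
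\[\sigma:=\sigma_p\otimes\sigma_\Delta\]
is a representation of $\GL_2(\bz/N\bz)$ for some $N=p^k\Delta$, and $-1$ acts trivially on it.

Let $\HH$ be the upper half plane and consider the modular curve
\[Y(N):=\SL_2(\bz)\backslash\bigl(\HH\times\GL_2(\bz/N\bz)\bigr).\]
Shapiro's lemma gives
\begin{equation}\label{shapiro}
\Hom_{\GL_2(\bz/N\bz)}\bigl(\sigma,H^1(Y(N),\bc)\bigr)\simeq H^1(\SL_2(\bz),\sigma^\vee).
\end{equation}

We first show that this space is nonzero. The group $\SL_2(\bz)/\{\pm1\}$ is the free product of the cyclic groups of order $2$ and $3$ generated by
\[S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad U=\begin{pmatrix}0&-1\\1&-1\end{pmatrix}.\]
By the Mayer--Vietoris sequence the dimension of (\ref{shapiro}) is at least
\[h:=\dim\sigma-\dim\sigma^S-\dim\sigma^U=\frac16\dim\sigma-\frac12\Tr\sigma(S)-\frac23\Real\Tr\sigma(U).\]
In the notation (\ref{ab}) the representation $\sigma_\Delta$ has dimension $\iota(\Delta)$, and the traces of $S$ and $U$ on it are $a(\eta)$ and $b(\eta)$. Setting $d=\dim\sigma_p$, $s=\Tr\sigma_p(S)$ and $u=\Real\Tr\sigma_p(U)$ we obtain
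\[\begin{array}{c|c|c|c|c|c|c}
\Delta&5&8&12&13&17&21\\ \hline
h&d+s&2d&4d&d+s+\frac43(d-u)&3d-s&4d+\frac43(d-u)
\end{array}\]
Since $|s|,|u|\leq d$ we have $h>0$ unless $\Delta\in\{5,13\}$ and $\sigma_p(S)=-1$. In that case $p$ is odd by assumption. The group $\sigma_p(\SL_2(\bz_p))=\sigma_p(\SL_2(\bz))$ is then generated by the scalar $-1$ and an element of order dividing $3$, so it has a quotient of order two. This is impossible because $\SL_2(\bz_p)$ is generated by pro-$p$ subgroups. Hence (\ref{shapiro}) is nonzero.

By the Eichler--Shimura isomorphism, the interior part of $\varinjlim_M H^1(Y(M),\bc)$ is a direct sum of finite parts of automorphic representations attached to newforms of weight two. The quotient by the interior part embeds into the boundary cohomology, which is parabolically induced and hence does not contain $\sigma_p$. So there is a newform $g$ whose representation $\pi$ contains $\sigma$, viewed as a representation of $\GL_2(\widehat\bz)$. Then $\pi_p$ is an unramified twist of $\pi(\tau)$, and $\pi_q$ is unramified for $q\nmid p\Delta$. For $q\mid\Delta$ the central character of $\pi_q$ agrees with $\eta$ on $\bz_q^\times$, and the conductor of $\pi_q$ divides $\Delta$ by Frobenius reciprocity. We conclude by $(*)$.
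\end{proof}

\section{Shimura curves and fields of odd degree}\label{shimura}

For a number field $F$ of degree $n$ and discriminant $d_F$ we denote by $\delta_F:=|d_F|^{1/n}$ the root discriminant. The proof of the next proposition follows the spectral method of \cite{Zo}, \cite{LMR} and \cite{Vo}. The curve we need is the quotient by all units of totally positive reduced norm, so we must also control the signatures of units.

\begin{prop}\label{odd}
Let $F$ be a totally real field of odd degree $n\geq3$ which satisfies $\AF(F)$. Then $n\leq13$ and $\delta_F<22$.
\end{prop}

\begin{proof}
Since $n$ is odd there is a quaternion algebra $B$ over $F$ which is ramified exactly at all but one of the infinite places. Let $\co_B$ be a maximal order and let $X$ be the Shimura curve over $F$ of level $\widehat{\co}_B^\times$. For each prime $\p$ of $F$, shrinking the level away from $\p$ gives a finite cover of $X$ with good reduction at $\p$ \cite{Car1}. So the Jacobian of $X$ has everywhere good reduction, and all geometric components of $X$ have genus zero.

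One of these components is $\Gamma\backslash\HH$, where $\Gamma$ is the group of units of $\co_B$ of totally positive reduced norm, modulo $\co_F^\times$. Let $\Gamma^1\subseteq\Gamma$ be the image of the units of reduced norm one. Let $2^r$ be the index of $(\co_F^\times)^2$ in the group of totally positive units of $F$. Then $[\Gamma:\Gamma^1]\leq2^r$ and $r\leq n-1$. Denote by $\lambda_1$ the first nonzero eigenvalue of the Laplacian on the compact orbifold $\Gamma\backslash\HH$. We have
\[\mathrm{area}(\Gamma^1\backslash\HH)=\frac{8\pi\, d_F^{3/2}\zeta_F(2)}{(2\pi)^{2n}},\qquad
\lambda_1\cdot\mathrm{area}(\Gamma\backslash\HH)\leq8\pi,\qquad
\lambda_1\geq\frac14-\Bigl(\frac7{64}\Bigr)^2=\frac{975}{4096}.\]
The first relation is Shimizu's formula, see \cite{Vo}. The second is the genus zero case of Zograf's inequality \cite{Zo}. The third follows from the Jacquet--Langlands correspondence and the bound $7/64$ towards the Ramanujan conjecture for $\GL_2/F$ \cite{BB}. Since $\zeta_F(2)>1$ we obtain
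\[d_F^{3/2}<\frac{4096}{975}\cdot 2^r(2\pi)^{2n}\]
and therefore
\begin{equation}\label{upper}
\log\delta_F<2.4506+\frac2{3n}\,(1.4354+r\log2).
\end{equation}
With $r\leq n-1$ this gives
\begin{equation}\label{upper2}
\log\delta_F<2.9127+\frac{0.495}{n}<3.08<\log22.
\end{equation}

Now assume $n\geq15$. We use Poitou's unconditional form of the Odlyzko bound \cite{Po}. For any totally real field $M$ of degree $m$ one has
\begin{equation}\label{poitou}
\log\delta_M\geq1+\gamma+\log4\pi-8.3174\,m^{-2/3}
\end{equation}
where $\gamma$ is Euler's constant. The right hand side exceeds $2.74$ for $m\geq15$ and exceeds $3.24$ for $m\geq30$.

If the class number of $F$ is even then $F$ has a totally real unramified quadratic extension $M$. We have $\delta_M=\delta_F$, so (\ref{poitou}) contradicts (\ref{upper2}). If the class number of $F$ is odd then $r\leq(n-1)/2$ by the theorem of Armitage and Fr\"ohlich \cite{ArF}. In this case (\ref{upper}) gives
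\[\log\delta_F<2.6817+\frac{0.726}n<2.731,\]
which contradicts (\ref{poitou}) for $M=F$.
\end{proof}

\begin{cor}\label{solvable}
Let $K$ be a totally real Galois field satisfying $\AF(K)$. Then the odd part of $[K:\bq]$ is at most $13$. In particular $[K:\bq]$ has at most one odd prime divisor, and $\Gal(K/\bq)$ is solvable.
\end{cor}

\begin{proof}
Apply Prop.~\ref{odd} to the fixed field of a Sylow $2$-subgroup. The last assertion follows from Burnside's $p^aq^b$ theorem.
\end{proof}

\section{The main result}\label{sec:main}

We can now prove the theorem stated in the introduction.

\begin{mainagain}
Let $K$ be a totally real number field, Galois over $\bq$. If $K\notin\E$ then there exists a nonzero abelian variety over $K$ with everywhere good reduction.
\end{mainagain}

\begin{proof}
Let $K$ be a counterexample of minimal degree and set $G:=\Gal(K/\bq)$. Then $G$ is non-abelian by Prop.~\ref{abelian} and solvable by Cor.~\ref{solvable}. By Lemma \ref{ur} and minimality, every proper subfield of $K$ which is Galois over $\bq$ lies in $\E$.

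Let $V$ be a minimal normal subgroup of $G$. It is an elementary abelian $\ell$-group for some prime $\ell$, and
\[L:=K^V\in\E.\]
So $G/V$ is cyclic of prime power order. The subgroup $V$ is not central since $G$ is non-abelian. Hence $G$ is not an $\ell$-group, and
\[G=V\rtimes C\]
with $C$ cyclic of order $2,3,4$ or $5$ and prime to $\ell$. The kernel of the action of $C$ on $V$ is normal in $G$ with non-abelian quotient, so it is trivial. As $V$ is an irreducible $C$-module, no element of $C\setminus\{1\}$ fixes a nontrivial element of $V$. In other words, the centralizer of any nontrivial element of $V$ is $V$. Finally, some prime ramifies in $K/L$ by Lemma \ref{classnumber}.

\begin{lem}\label{disjoint}
If $K/L$ is ramified above a prime $p\neq\ell$ then $p$ is unramified in $L$.
\end{lem}

\begin{proof}
Let $I\subseteq G$ be an inertia group at $p$, so that $I\cap V\neq1$. The wild inertia group and $I\cap V$ are normal subgroups of $I$ of coprime orders, hence they commute. So the wild inertia group lies in $V$ and is trivial. Then $I$ is cyclic. It centralizes $I\cap V$, and therefore $I\subseteq V$.
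\end{proof}

\begin{lem}\label{ellodd}
The prime $\ell$ is odd.
\end{lem}

\begin{proof}
Assume $\ell=2$. Then $L$ has degree $3$ or $5$ and conductor $7,9,11,13$ or $19$, and $[K:\bq]\geq12$.

Suppose $K/L$ is ramified above an odd prime $p$. Then $\sqrt{p^*}\in K^{ur}$ by Lemma \ref{genus}. If $p\equiv1\bmod4$ then $L(\sqrt p)$ is a real abelian subfield of $K^{ur}$ of degree $6$ or $10$, contradicting Lemma \ref{ur} and Prop.~\ref{abelian}. If $p\equiv3\bmod4$ then $E:=K(\sqrt{-p})$ is a CM field, unramified over $K$, with Galois group $G\times\bz/2\bz$. Its maximal abelian subfield is $L(\sqrt{-p})$. By Lemma \ref{disjoint} the prime $p$ has ramification index $2$ in $L(\sqrt{-p})$, and all other primes have odd ramification index. Hence $w_E\leq6$, and Prop.~\ref{cmprop} contradicts $\AF(K)$.

So $K/L$ is unramified outside $2$. Thus $K$ is generated over $L$ by square roots of totally positive elements with even valuation at all odd primes. For each of the five conductors the prime $2$ is inert in $L$. By Lemma \ref{classnumber} all ideals of $L$ are principal and all totally positive units are squares. Hence $K\subseteq L(\sqrt2)$, which is abelian over $\bq$, a contradiction.
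\end{proof}

By Cor.~\ref{solvable} the group $C$ now has order $2$ or $4$, and its involution acts on $V$ by inversion. Let $\bq(\sqrt\Delta)$ be the quadratic subfield of $L$, where $\Delta\in\{5,8,12,13,17,21\}$ is its discriminant.

\begin{lem}\label{inert}
Let $p$ be a prime which is unramified in $L$ and ramified in $K$. Then either $|C|=4$ and $p$ is inert in $L$, or $p=2$ and $\Delta\in\{5,13\}$.
\end{lem}

\begin{proof}
Let $I\subseteq D$ be an inertia and a decomposition group at $p$, so that $1\neq I\subseteq V$. Consider the image of $D$ in $C$.

If this image is trivial then $D$ is abelian, and $K^{ur}$ contains a cyclic field $M$ of odd degree $\ell$ by Lemma \ref{genus}. The real abelian field $M(\sqrt\Delta)$ has degree $2\ell\geq6$, contradicting Lemma \ref{ur} and Prop.~\ref{abelian}.

If the image has order two, choose a character $\theta$ of $D\cap V$ which is nontrivial on $I$. Its conjugate under $D$ is $\theta^{-1}\neq\theta$. So the induced representation $\tau$ of $D$ is irreducible, and its determinant is trivial on $I$. If $(p,\Delta)\neq(2,5),(2,13)$ then Prop.~\ref{supercuspidal} applies to $\tau$. The resulting newform satisfies the assumption of Lemma \ref{goodred}, because $\tau$ factors through $D$ and $\sqrt\Delta\in K$. This contradicts $\AF(K)$.

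If the image has order four then $p$ is inert in $L$.
\end{proof}

It remains to consider the three possibilities for $L$.

\medskip
\emph{Case 1: $L=\bq(\sqrt\Delta)$.} Here $V$ is cyclic of order $\ell$. It corresponds to an idele class character $\theta$ of $L$ of order $\ell$ whose conjugate under $\Gal(L/\bq)$ is $\theta^{-1}$. The restriction of $\theta$ to $\widehat{\co}_L^\times$ is nontrivial, and it is trivial on $\co_L^\times$ because $\ell$ is odd. By Lemmas \ref{disjoint} and \ref{inert}, the character $\theta$ can only ramify above $2$ if $\Delta\in\{5,13\}$, and above $\ell$ if $\ell\mid\Delta$.

Suppose $\theta$ ramifies above $2$. Then $\co_L/2\co_L=\bF_4$, hence $\ell=3$ and $\theta$ has conductor $2$. But $\bF_4^\times$ is generated by the unit $(1+\sqrt5)/2$ or $(3+\sqrt{13})/2$, respectively. This is a contradiction.

So $\ell\mid\Delta$, and $\theta$ induces a nontrivial character of
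\[H:=\bz_\ell[\sqrt\Delta]^\times/\bz_\ell^\times\]
which is trivial on $\co_L^\times$. Each element of $H$ has a unique representative $1+t\sqrt\Delta$ with $t\in\bz_\ell$, and the condition $v_\ell(t)\geq k$ defines a subgroup of index $\ell^k$. Taking $\ell$-th powers increases $v_\ell(t)$ by exactly one. For $\ell\geq5$ this is clear from the binomial formula. For $\ell=3$ the parameter of the cube is $3t(1+\frac\Delta3t^2)/(1+3\Delta t^2)$, and $\Delta/3\in\{4,7\}$ is congruent to $1$ modulo $3$. Hence any element with $t\in\bz_\ell^\times$ generates $H$ topologically. For $\Delta=5,12,13,17,21$ the units
\[\frac{1+\sqrt5}2,\qquad\frac{4+\sqrt{12}}2,\qquad\frac{3+\sqrt{13}}2,\qquad4+\sqrt{17},\qquad\frac{5+\sqrt{21}}2\]
have this property for every odd $\ell\mid\Delta$. This is again a contradiction.

\medskip
\emph{Case 2: $L$ is the quartic field of conductor $15$.} The integer $n:=|V|$ is odd, and $n\geq5$ since $C$ acts faithfully. Set $\zeta:=\zeta_{15}$ and $E:=K(\zeta)$. The quadratic extension $\bq(\zeta)/L$ is unramified, so $E$ is a CM field unramified over $K$. We have $E=K(\sqrt{-3})$, hence the maximal abelian subfield of $E$ is $\bq(\zeta)$ and $w_E=30$. The unit $u_0:=1-\zeta$ satisfies $u_0/\bar u_0=-\zeta$, and therefore generates $\co_E^\times/\co_K^\times$.

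Identify $\Gal(E/\bq)$ with the set of complex embeddings of $E$. Up to complex conjugation the embeddings of $\bq(\zeta)$ are $\tau_k:\zeta\mapsto e^{2\pi ik/15}$ for $k=1,2,4,7$, and each has $n$ extensions to $E$. We have
\[\arg\tau_k(u_0)=(2k-15)\cdot\frac{\pi}{30}.\]
Put $(s_1,s_2,s_4,s_7):=(1,-1,-1,5)$. For each $k$ choose $(n+s_k)/2$ of the extensions of $\tau_k$, together with the complex conjugates of the other $(n-s_k)/2$. This defines a CM type $\Phi$ with
\[\arg N_\Phi(u_0)=(-13+11+7-5)\cdot\frac\pi{30}=0.\]
Since $|N_\Phi(u_0)|^2=N_{E/\bq}(u_0)=1$ we get $N_\Phi(u_0)=1$, and Prop.~\ref{cmprop} contradicts $\AF(K)$.

\medskip
\emph{Case 3: $L$ is the quartic field of conductor $17$.} The group $C$ acts freely on $V\setminus\{1\}$, so $n:=|V|$ is $5$, $9$ or $13$ by Cor.~\ref{solvable}. The field $F:=K^C$ is totally real of degree $n$, and $\delta_F<22$ by Prop.~\ref{odd}. We estimate $d_F$ as the Artin conductor of the permutation representation of $G$ on $G/C$.

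By Lemma \ref{disjoint} the inertia groups at $17$ are conjugate to $C$. The group $C$ has one fixed point and $(n-1)/4$ free orbits on $G/C$. Hence $v_{17}(d_F)=3(n-1)/4$.

Let $p$ be a prime above which $K/L$ ramifies. By Lemmas \ref{disjoint} and \ref{inert} it is inert in $L$, and in particular $p\neq2$. Its inertia group is then a nontrivial $C$-submodule of $V$, hence equal to $V$, which acts transitively on $G/C$. So $v_p(d_F)\geq n-1$. If $p=\ell$ then $V$ is also the wild inertia group and $v_p(d_F)\geq2(n-1)$. Setting $p':=p$ for $p\neq\ell$ and $p':=p^2$ for $p=\ell$ we obtain
\begin{equation}\label{last}
22>\delta_F\geq\bigl(17^{3/4}p'\bigr)^{1-1/n}.
\end{equation}
For $p'\geq7$ the right hand side exceeds $25$. Hence $p\in\{3,5\}$ and $p\neq\ell$. The ramification is tame, so $V$ is cyclic and $n=\ell$ divides $p^4-1$. This leaves $(p,\ell)=(5,13)$ and $(p,\ell)=(3,5)$. In the first case the right hand side of (\ref{last}) exceeds $31$.

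So $K/L$ is cyclic of degree $5$ and conductor $3$. It corresponds to a character of order $5$ of $(\co_L/3\co_L)^\times=\bF_{81}^\times$ which is trivial on $\co_L^\times$. The Gaussian periods generating $L$ are units with minimal polynomial
\[x^4+x^3-6x^2-x+1.\]
This polynomial has discriminant $4\cdot17^3$, so it is irreducible modulo the inert prime $3$. Let $y\in\bF_{81}$ be the image of one of these units. The group $\bF_{81}^\times$ is cyclic of order $80$ and $y$ lies in the kernel of a character of order $5$, so $y^{16}=1$. Since $y\notin\bF_9$ we get $y^9=-y$. Then the minimal polynomial of $y$ over $\bF_3$ is even, which is not the case. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmcor}]
Complex conjugation is central in $\Gal(K/\bq)$. By Lemma \ref{ur} and Thm.~\ref{main} the quotient by it is cyclic of order at most $5$. Hence $K$ is abelian of degree at most $10$.

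Let $X_p$ be the group of $p$-components of the Dirichlet characters of $K$. The abelian field with character group $\prod_pX_p$ is unramified over $K$. So the subgroup $X^+$ of even characters in $\prod_pX_p$ belongs to a field in $\E$. If two of the groups $X_p$ contain an odd character then $X^+$ projects onto every $X_p$. Every ramified prime then divides the conductor of this field, which has at most two prime divisors. If only $X_q$ contains an odd character then $\prod_{p\neq q}X_p\subseteq X^+$. Since $X^+$ is cyclic of prime power order, at most one factor of this product is nontrivial.
\end{proof}

\end{document}
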